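\documentclass{amsart}

\usepackage{amsthm,amsmath,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}

\def\dd{\mathrm{d}}
\def\CH{\mathcal{H}}
\def\E{\mathbb{E}}
\def\PP{\mathbb{P}}
\def\R{\mathbb{R}}
\def\N{\mathbb{N}}
\def\Ent{\mathrm{Ent}}
\def\SO{\mathrm{SO}}
\def\SU{\mathrm{SU}}

\title[Gaussian realization of Furstenberg entropy]{Gaussian realization of Furstenberg entropy for stationary actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the Furstenberg entropy realization problem for $\SO(n,1)$, $\SU(n,1)$ and their lattices. For every admissible measure with finite first moment, the entropies of the ergodic stationary actions fill the whole interval from $0$ to the entropy of the Poisson boundary. Thus, among simple Lie groups and their lattices, the stationary entropy gap characterizes property (T). Under suitable moment conditions, we also prove full realization for groups with positive first $\ell^2$-Betti number and for cubulated hyperbolic groups. The actions are obtained by adding Gaussian noise to the boundary value of a harmonic cocycle.
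\end{abstract}

\maketitle

\section{Introduction}

A nonamenable group can act on a compact space without preserving any probability measure, so much of its ergodic theory is carried out with stationary measures. Let $G$ be a locally compact group. Let $\mu\in\mathrm{Prob}(G)$ be \textbf{admissible}, that is, absolutely continuous and not supported on a proper closed subsemigroup. A probability $G$-space $(X,\nu)$ is \textbf{stationary} if $\mu\ast\nu=\nu$. Its \textbf{Furstenberg entropy} \cite{Fu63b} is
$$h_\mu(X,\nu)=-\int_G\int_X\log\frac{\dd g^{-1}\nu}{\dd\nu}\,\dd\nu\,\dd\mu(g).$$
This number vanishes exactly when $\nu$ is invariant, and it takes its largest value $h(\mu)$ on the Poisson boundary. The \textbf{entropy realization problem}, which goes back to Nevo--Zimmer \cite{NZ00}, asks for the set
$$\Ent(G,\mu)=\{h_\mu(X,\nu)\mid (X,\nu)\text{ is ergodic and stationary}\}\subset[0,h(\mu)].$$
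We say that $(G,\mu)$ has \textbf{full realization} if this set is $[0,h(\mu)]$, and that it has an \textbf{entropy gap} if $0$ is isolated in this set.

Nevo \cite{Ne03} showed that property (T) forces an entropy gap. In the other direction, Nevo--Zimmer \cite{NZ00} found infinitely many values for $\mathrm{PSL}_2(\R)$, and Bowen \cite{Bo14} proved full realization for the simple random walk on a free group. Hartman--Tamuz \cite{HT15} ruled out a gap for finitely supported measures on virtually free groups. Bowen's theorem was extended to more measures, to lamplighter groups and to $\mathrm{SL}_2(\mathbb Z)$ in \cite{HY18,RY,BZ23}. Brieussel--Zheng \cite{BZ23} also determined the entropy values for $\mathrm{SL}_d(\R)$, obtaining the full interval when $d=2$. These results use random walks on coset spaces of random subgroups, so they need a large supply of subgroups. To the best of our knowledge, full realization was open for $\SO(n,1)$ with $n\geq3$, for $\SU(n,1)$ with $n\geq2$, and for finitely supported measures on surface groups. For large $n$, we know of no earlier result excluding even a gap for $\SU(n,1)$.

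Much more is known if stationarity is dropped. Every countable group without property (T) has properly nonsingular ergodic actions of arbitrarily small entropy \cite{BHT16}. Arano--Isono--Marrakchi \cite{AIM21} obtained nonsingular actions with almost vanishing entropy for locally compact groups by means of the Gaussian functor. Recently Zhou \cite{Zh23} proved the analogue for $\mathrm{II}_1$ factors, with Shlyakhtenko's semicircular functor in place of the Gaussian one. The last two papers share one idea: a functor turns Hilbert space data into a nonlinear object, whose entropy is then controlled by Hilbert space norms. The measures and states obtained there are not required to be stationary. Indeed no such general theorem holds in the stationary setting, since every stationary action of $\mathbb Z$ preserves its measure.

Here we make this idea produce stationary spaces. Our first result settles the realization problem for all simple Lie groups with finite center that lack property (T), and for their lattices.

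\begin{letterthm}\label{thm A}
Let $L$ be a connected noncompact simple Lie group with finite center, and let $G$ be either $L$ or a lattice in $L$. Let $\mu$ be an admissible measure on $G$ with finite first moment in the symmetric space of $L$. Then the following are equivalent:
\begin{itemize}
\item[(i)] $L$ is locally isomorphic to some $\SO(n,1)$ or $\SU(n,1)$;
\item[(ii)] $G$ does not have property (T);
\item[(iii)] $(G,\mu)$ has no entropy gap;
\item[(iv)] $\Ent(G,\mu)=[0,h(\mu)]$.
\end{itemize}
\end{letterthm}

The same construction gives full realization for large classes of countable groups.

\begin{letterthm}\label{thm B}
Let $\mu$ be an admissible measure on a countable group $G$. Then $\Ent(G,\mu)=[0,h(\mu)]$ in each of the following cases:
\begin{itemize}
\item[(i)] $G$ is finitely generated, $\beta_1^{(2)}(G)>0$, and $\mu$ has finite second moment;
\item[(ii)] $G$ is a nonamenable discrete subgroup of a Lie group $L$ as in Theorem \ref{thm A}(i), and $\mu$ has finite first moment in the symmetric space of $L$;
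\item[(iii)] $G$ is a nonelementary hyperbolic group acting properly and cocompactly on a $\mathrm{CAT}(0)$ cube complex, and $\mu$ has finite first moment.
\end{itemize}
\end{letterthm}

Both theorems come from the following general one. The terminology for cocycles is recalled in subsection \ref{cocycles}.

\begin{letterthm}\label{thm C}
Let $\mu$ be an admissible measure on $G$. Let $b$ be an unbounded cocycle into a nonamenable orthogonal representation of $G$, with $\int\Vert b\Vert^2\dd\mu<\infty$. Then there is a $\mu$-boundary $B_b$ with $h_\mu(B_b)>0$ such that
$$[0,h_\mu(B_b)]\subset\Ent(G,\mu).$$
In particular, $(G,\mu)$ has no entropy gap.
\end{letterthm}

In \cite{Zh23}, a state is replaced by a weighted average of its convolutions, which gives the weak form of stationarity $\varphi\ast\varphi_i\leq2\varphi_i$. We instead convolve a Gaussian measure with $\mu$ infinitely many times. Nonamenability of the representation, which is the absence of a hypertrace, makes this process converge. The limit is the law of $W+\sqrt s\,b_\infty$, where $W$ is white noise, $b_\infty$ is the limit of the cocycle along the random walk, and $s\geq0$ is a parameter. The main point is that the entropy of this law is a Lipschitz function of $s$.

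Several ideas are borrowed. The way information depends on the strength of a signal in Gaussian noise is classical, see \cite{GSV05}. On a tree, our model is close to the hidden path problem of \cite{ACHZ08}, to Kahane's multiplicative chaos \cite{Kah85}, and to the phase transition studied in \cite{AIM21}. The study of a harmonic cocycle through the tensor square of its representation follows Ozawa \cite{Oz18}.

We do not determine $\Ent(G,\mu)$ for Kazhdan groups such as $\mathrm{Sp}(n,1)$, and we claim no improvement of the known moment conditions for free groups.

\medskip
\noindent{\bf Conventions.} Groups are locally compact and second countable, $\mu$ is always admissible, and probability spaces are standard. Hilbert spaces are separable and representations are strongly continuous. The space $\CH$ is real, with a fixed orthonormal basis $(e_i)$. Entropies take values in $[0,\infty]$.

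\section{Preliminaries}

\subsection{Stationary spaces and boundaries}\label{stationary}
We refer to \cite{Fur02,KV83,NZ00} for the facts in this subsection. Let $g_1,g_2,\ldots$ be independent with law $\mu$, and put $w_0=e$ and $w_n=g_1\cdots g_n$.

A stationary measure is quasi-invariant. Each $G$-invariant $\sigma$-subalgebra of a stationary space defines a stationary factor, which is ergodic if the original space is. An ergodic stationary measure $\nu$ is the only stationary probability measure that is absolutely continuous with respect to $\nu$.

The measurable functions on the \textbf{Poisson boundary} $(B,\nu_B)$ are the functions of the path $(w_n)$ that are invariant under the shift $(w_n)\mapsto(w_{n+1})$. The group acts by left translation of paths. We write $\mathrm{bnd}\in B$ for the point defined by $(w_n)$. Then $\mathrm{bnd}=g_1\mathrm{bnd}'$, where $\mathrm{bnd}'$ has law $\nu_B$ and is independent of $g_1$. A function $f\in L^\infty(B)$ is determined by its Poisson transform $g\mapsto\int f\,\dd g\nu_B$. A factor of $B$ is called a \textbf{$\mu$-boundary}. If $G$ is nonamenable, then $h(\mu)>0$.

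Suppose that $G$ is countable and that the Shannon entropy $H(\mu)$ is finite. Let $B_0$ be a $\mu$-boundary, and let $p_n$ be the conditional law of $w_n$ given the image of $\mathrm{bnd}$ in $B_0$. By \cite[Section 4]{Ka00},
\begin{equation}\label{shannon}
-\frac1n\log p_n(w_n)\longrightarrow h(\mu)-h_\mu(B_0)\quad\text{almost surely},
\end{equation}
and this limit is zero only if $B_0=B$.

\subsection{Mutual information}
Write $D(\cdot\Vert\cdot)$ for relative entropy. The \textbf{mutual information} $I(U;V)$ of two random variables with values in Polish spaces is the relative entropy of their joint law with respect to the product of their laws. It depends only on the completed $\sigma$-algebras that they generate, and it vanishes only if they are independent. We use the following standard properties (see \cite{PW25}).
\begin{itemize}
\item[(I1)] If $V'$ is a function of $V$ and of a variable independent of $(U,V)$, then $I(U;V')\leq I(U;V)$.
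\item[(I2)] $I(U_1,\ldots,U_n;V)=\sum_{k=1}^n I(U_k;V\mid U_1,\ldots,U_{k-1})$.
\item[(I3)] If $V$ and $V'$ are conditionally independent given $U$, then $I(U;V,V')\leq I(U;V)+I(U;V')$.
\item[(I4)] $I(U;V)\leq\E\, D(\mathrm{Law}(V\mid U)\Vert\lambda)$ for every probability measure $\lambda$, with equality for $\lambda=\mathrm{Law}(V)$.
\item[(I5)] $I(U;V)$ is lower semicontinuous under convergence in law of $(U,V)$.
\end{itemize}
If $(X,\nu)$ is stationary and $(g,x)$ has law $\mu\otimes\nu$, then $gx$ has law $\nu$. So (I4) gives
\begin{equation}\label{h=I}
h_\mu(X,\nu)=\int_G D(g\nu\Vert\nu)\,\dd\mu(g)=I(g;gx).
\end{equation}

\subsection{Cocycles and hypertraces}\label{cocycles}
Let $\pi$ be an orthogonal representation of $G$ on $\CH$, and put $\pi(\mu)=\int\pi(g)\,\dd\mu(g)$. A \textbf{cocycle} is a continuous map $b:G\to\CH$ with $b(gg')=b(g)+\pi(g)b(g')$. It is \textbf{harmonic} if it is $\mu$-integrable and $\int b\,\dd\mu=0$.

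Following Bekka \cite{Be90}, $\pi$ is \textbf{amenable} if it has a hypertrace, that is, an $\mathrm{Ad}\,\pi$-invariant state on $B(\CH_{\mathbb C})$. This is the case if $\pi$ has a nonzero finite-dimensional subrepresentation. It is also the case if some $\pi\otimes\rho$ has almost invariant vectors $\eta_n$: take a cluster point of the states $T\mapsto\langle(T\otimes1)\eta_n,\eta_n\rangle$. Conversely, if $\pi$ is amenable, then $\pi\otimes\pi$ has almost invariant vectors \cite[Theorem 5.1]{Be90}. By restricting states to corners, we see that a finite direct sum of nonamenable representations is nonamenable.

For $p<\infty$, we call $\pi$ \textbf{strongly $L^p$} if there is a dense subspace $\CH_0\subset\CH$ such that $g\mapsto\langle\pi(g)u,v\rangle$ belongs to $L^p(G)$ for all $u,v\in\CH_0$.

\subsection{The Gaussian functor}
A \textbf{white noise} on $\CH$ is a linear family $(W(v))_{v\in\CH}$ of centered jointly Gaussian variables with $\E W(v)^2=\Vert v\Vert^2$. The Gaussian functor associates with $\pi$ a measure preserving action $G\curvearrowright(\Omega,\gamma)$ and a white noise $W$ on $\Omega$ such that
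$$W(v)(g\omega)=W(\pi(g)^{-1}v)(\omega).$$
This action is ergodic if $\pi$ has no nonzero finite-dimensional subrepresentation \cite[Appendix A.7]{BHV08}.

A continuous linear map $Y$ from $\CH$ to square integrable random variables will be identified with the random sequence $(Y(e_i))_i\in\R^\N$. The completed $\sigma$-algebra it generates does not depend on the basis. A vector $u\in\CH$ is identified with $\langle u,\cdot\rangle$. Computing one coordinate at a time gives
\begin{equation}\label{CM}
D(\mathrm{Law}(W+u)\Vert\mathrm{Law}(W))=\tfrac12\Vert u\Vert^2.
\end{equation}

\section{Harmonic cocycles and their Gaussian boundaries}

This section constructs the stationary spaces and the cocycle needed for the Lie groups. We begin by turning the absence of a hypertrace into a decay estimate.

\begin{lemma}\label{gap}
\begin{itemize}
\item[(1)] Let $\sigma$ be a unitary representation with unit vectors $\xi_n$ such that $\int\Vert\sigma(g)\xi_n-\xi_n\Vert^2\dd\mu(g)\to0$. Then $\sigma$ has almost invariant vectors.
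\item[(2)] If $\pi$ is nonamenable, then $1-\pi(\mu)$ is invertible, and there are $C>0$ and $0<\theta<1$ such that
\begin{equation}\label{decay}
\E\langle\pi(w_n)u,v\rangle^2\leq C\theta^n\Vert u\Vert^2\Vert v\Vert^2\qquad(u,v\in\CH,\ n\geq0).
\end{equation}
\item[(3)] If $G$ is nonamenable and $\pi$ is strongly $L^p$, then $\pi$ is nonamenable.
\end{itemize}
\end{lemma}

\begin{proof}
(1) Along a subsequence, $\Vert\sigma(g)\xi_n-\xi_n\Vert\to0$ for $\mu$-almost every $g$. The elements $g$ for which this convergence holds form a Borel subgroup of positive Haar measure. This subgroup is open, hence closed, and it carries $\mu$. So it is $G$. Thus the positive definite functions $\langle\sigma(\cdot)\xi_n,\xi_n\rangle$ tend to $1$ pointwise, hence weak$^*$ in $L^\infty(G)$. By Raikov's theorem they tend to $1$ uniformly on compact sets.

(2) Let $\sigma$ be the complexification of $\pi$ or of $\pi\otimes\pi$. Suppose that $\sigma(\mu)$ has spectral radius $1$. Then it has an approximate eigenvalue $z$ with $|z|=1$. The corresponding unit vectors satisfy
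$$\int\Vert\sigma(g)\xi_n-z\xi_n\Vert^2\dd\mu(g)=2-2\,\mathrm{Re}\big(\bar z\langle\sigma(\mu)\xi_n,\xi_n\rangle\big)\to0.$$
Applying (1) to $\xi_n\otimes\bar\xi_n$, we see that $\sigma\otimes\bar\sigma$ has almost invariant vectors. This representation has the form $\pi\otimes\rho$, so $\pi$ is amenable, a contradiction. Hence both spectral radii are less than $1$. It remains to note that the left side of \eqref{decay} equals $\langle(\pi\otimes\pi)(\mu)^n(u\otimes u),v\otimes v\rangle$.

(3) If $4k\geq p$, then $\pi^{\otimes2k}$ has square integrable coefficients on a dense subspace. So it is weakly contained in the regular representation \cite{CHH88}. If $\pi$ were amenable, then $\pi^{\otimes2k}$ would have almost invariant vectors, and $G$ would be amenable.
\end{proof}

Now let $\pi$ and $b$ be as in Theorem \ref{thm C}. By Lemma \ref{gap}(2), there is a unique $u\in\CH$ such that $b(g)+\pi(g)u-u$ is harmonic. This changes $b$ by a bounded function, so \emph{we assume from now on that $b$ is harmonic}. Put
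$$\ell=\int\Vert b\Vert^2\dd\mu,\qquad d_k=\pi(w_{k-1})b(g_k).$$
The zero set of $b$ is a proper closed subgroup, so $\ell>0$. The $d_k$ are martingale differences, and $b(w_n)=d_1+\cdots+d_n$. Hence
\begin{equation}\label{energy}
\E\Vert b(w_n)\Vert^2=n\ell.
\end{equation}

Although $b(w_n)$ is unbounded in $L^2$, the next lemma shows that each of its coordinates converges.

\begin{lemma}\label{limit}
For every $v\in\CH$, the limit $b_\infty(v)=\lim_n\langle b(w_n),v\rangle$ exists almost surely and in $L^2$. It defines a bounded linear map $b_\infty:\CH\to L^2(B,\nu_B)$ with
$$\E\, b_\infty(v)=0,\qquad\E[b_\infty(v)\mid g_1]=\langle b(g_1),v\rangle.$$
Moreover, for every $g\in G$ and almost every $\xi\in B$,
\begin{equation}\label{equivariance}
b_\infty(v)(g\xi)=b_\infty(\pi(g)^{-1}v)(\xi)+\langle b(g),v\rangle.
\end{equation}
\end{lemma}

\begin{proof}
Since $g_k$ is independent of $w_{k-1}$, \eqref{decay} gives
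\begin{equation}\label{dk}
\E\langle d_k,v\rangle^2\leq C\ell\,\theta^{k-1}\Vert v\Vert^2.
\end{equation}
So the martingale $\langle b(w_n),v\rangle$ is bounded in $L^2$ by a constant multiple of $\Vert v\Vert$. This gives the convergence, the boundedness of $b_\infty$, and the two expectations.

The function $\limsup_n\langle b(w_n),v\rangle$ is defined on every path and is shift invariant. So it is a function on $B$. Finally, \eqref{equivariance} follows from
$$\langle b(gw_n),v\rangle=\langle b(w_n),\pi(g)^{-1}v\rangle+\langle b(g),v\rangle.\qedhere$$
\end{proof}

Consider the stationary space $(\Omega\times B,\gamma\otimes\nu_B)$. For $s\geq0$, put
$$Y_s(v)=W(v)+\sqrt s\,b_\infty(v)\qquad(v\in\CH).$$
By \eqref{equivariance}, we have $Y_s(v)\circ g=Y_s(\pi(g)^{-1}v)+\sqrt s\langle b(g),v\rangle$. So $Y_s$ generates a $G$-invariant $\sigma$-algebra, and so does $b_\infty$.

\begin{definition}
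We write $B_b$ for the $\mu$-boundary generated by $b_\infty$. The \textbf{Gaussian boundary} $X_s$ is the factor of $\Omega\times B$ generated by $Y_s$.
\end{definition}

In probabilistic statements we take $W$ independent of the walk, and we evaluate $b_\infty$ at $\mathrm{bnd}$.

\begin{lemma}\label{ergodic}
The stationary spaces $X_s$ and $B_b$ are ergodic, and
$$h_\mu(X_s)=I(g_1;Y_s),\qquad h_\mu(B_b)=I(g_1;b_\infty)>0.$$
\end{lemma}

\begin{proof}
For ergodicity it suffices to treat $\Omega\times B$. Let $f\in L^\infty(\Omega\times B)$ be invariant, and put $F(\omega)=\int f(\omega,\xi)\,\dd\nu_B(\xi)$. Then
$$\int f(\omega,g\xi)\,\dd\nu_B(\xi)=F(g^{-1}\omega).$$
By stationarity, $F=\int F\circ g^{-1}\,\dd\mu(g)$. So $F$ is invariant, by strict convexity of $L^2(\Omega)$. The action on $\Omega$ is ergodic because $\pi$ is nonamenable. Hence $F$ is a constant $c$. For every $\phi\in L^1(\Omega)$, the function $\xi\mapsto\int\phi(\omega)(f(\omega,\xi)-c)\,\dd\gamma(\omega)$ now has zero Poisson transform. Therefore $f=c$.

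Let $(g,\omega,\xi)$ have law $\mu\otimes\gamma\otimes\nu_B$. Since $\gamma$ is invariant, $(g,g\omega,g\xi)$ has the same law as $(g_1,\omega,\mathrm{bnd})$, with $\omega$ independent of the walk. The two entropy formulas follow from \eqref{h=I}. If $b_\infty$ were independent of $g_1$, then Lemma \ref{limit} would give $b(g_1)=0$ almost surely. This is impossible, since $\ell>0$.
\end{proof}

The last lemma of this section supplies the cocycle for Theorem \ref{thm A}. Its existence is due to Faraut--Harzallah, and we check the integrability that we need.

\begin{lemma}\label{rank one}
Let $L$ be a connected simple Lie group with finite center that is locally isomorphic to $\SO(n,1)$ or $\SU(n,1)$. Let $o$ be a point of the associated hyperbolic space. Then $L$ has an orthogonal representation $\pi$ and a cocycle $b$ with
$$\Vert b(g)\Vert^2=\log\cosh d(o,go).$$
For large $p$, both $\pi$ and its restriction to any discrete subgroup are strongly $L^p$.
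\end{lemma}

\begin{proof}
On $\R^{n+1}$ or $\mathbb C^{n+1}$, let $[x,y]=x_0\bar y_0-\sum_{i\geq1}x_i\bar y_i$. Points of hyperbolic space are represented by vectors with $[x,x]=1$, and $\cosh d(x,y)=|[x,y]|$. The kernel $\log\cosh d$ is conditionally of negative type (\cite{FH74}, see also \cite[Section 2.11]{BHV08}). So there are an affine isometric action of $L$ on some $\CH$ and an equivariant map $\Phi$ from hyperbolic space to $\CH$ with
$$\Vert\Phi(x)-\Phi(y)\Vert^2=\log|[x,y]|.$$
We may assume that the differences $\Phi(x)-\Phi(x')$ span a dense subspace $\CH_0$. Let $\pi$ be the linear part of the action, and put $b(g)=\Phi(go)-\Phi(o)$. Then
\begin{equation}\label{cross}
2\big\langle\Phi(x)-\Phi(x'),\pi(g)(\Phi(y)-\Phi(y'))\big\rangle=\log\frac{|[x,gy']|\,|[x',gy]|}{|[x,gy]|\,|[x',gy']|}.
\end{equation}

Take $o=(1,0,\ldots,0)$, and represent $g$ by a matrix $ka_tk'$. Here $k$ and $k'$ lie in the compact stabilizer of $o$, $t=d(o,go)$, and $a_t$ is the hyperbolic rotation in the first two coordinates. Uniformly for $x,y$ in compact sets,
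$$[x,a_ty]=\tfrac12e^t(x_0-x_1)\overline{(y_0+y_1)}+O(1).$$
Also $|x_0\pm x_1|\geq1/(2|x_0|)$ whenever $[x,x]=1$. The leading terms cancel in \eqref{cross}, so that expression is $O(e^{-d(o,go)})$. Balls in hyperbolic space have at most exponential volume growth. Hence, for large $p$, the function $e^{-p\,d(o,go)}$ is integrable on $L$ and summable over every discrete subgroup.
\end{proof}

\section{Proofs of the main results}

We first prove a precise form of Theorem \ref{thm C}.

\begin{theorem}\label{main}
Let $\pi$ be nonamenable, and let $b$ be a nonzero harmonic cocycle with $\ell=\int\Vert b\Vert^2\dd\mu<\infty$. Put $h_s=h_\mu(X_s)$. Then $h_0=0$, $\lim_{s\to\infty}h_s=h_\mu(B_b)>0$, and
\begin{equation}\label{lipschitz}
h_s\leq h_{s+\delta}\leq h_s+\frac{\delta\ell}{2}\qquad(s\geq0,\ \delta>0).
\end{equation}
Consequently, $[0,h_\mu(B_b)]\subset\Ent(G,\mu)$.
\end{theorem}

\begin{proof}
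We use Lemma \ref{ergodic} throughout. Since $Y_0=W$ is independent of $g_1$, we have $h_0=0$. By (I1), $h_s\leq I(g_1;b_\infty)$ for every $s$. As $s\to\infty$, the sequence $s^{-1/2}Y_s$ converges almost surely to $b_\infty$ in $\R^\N$. So (I5) gives $h_s\to I(g_1;b_\infty)=h_\mu(B_b)$.

Fix $s$ and $\delta$, and put $r=s/(s+\delta)$. Let $W'$ be a second white noise, independent of $W$ and of the walk. Jointly with the walk, $\sqrt r\,Y_{s+\delta}+\sqrt{1-r}\,W'$ has the same law as $Y_s$. By (I1), this proves the first inequality in \eqref{lipschitz}.

For the second inequality, put
$$Z_n=W'+\sqrt\delta\,b(w_n),\qquad Z_\infty=W'+\sqrt\delta\,b_\infty,\qquad a_n=I(g_1;Y_s,Z_n).$$
Jointly with the walk, $\sqrt r\,Y_s+\sqrt{1-r}\,Z_\infty$ has the same law as $Y_{s+\delta}$. Also $Z_n\to Z_\infty$ almost surely in $\R^\N$, by Lemma \ref{limit}. So (I1) and (I5) give
\begin{equation}\label{liminf}
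h_{s+\delta}\leq I(g_1;Y_s,Z_\infty)\leq\liminf_n a_n.
\end{equation}
We will bound the averages of the $a_n$.

Let $1\leq k\leq n$. Condition on $g_1,\ldots,g_{k-1}$, and write $g=w_{k-1}$. Let $b'_\infty$ be the limit of Lemma \ref{limit} for the walk with increments $g_k,g_{k+1},\ldots$. By the cocycle identity, for each $v\in\CH$,
\begin{align*}
Y_s(\pi(g)v)-\sqrt s\,\langle b(g),\pi(g)v\rangle&=W(\pi(g)v)+\sqrt s\,b'_\infty(v),\\
Z_n(\pi(g)v)-\sqrt\delta\,\langle b(g),\pi(g)v\rangle&=W'(\pi(g)v)+\sqrt\delta\,\langle b(g_k\cdots g_n),v\rangle.
\end{align*}
Under the conditional law, the two left sides generate the same $\sigma$-algebras as $Y_s$ and $Z_n$ respectively. The processes $W\circ\pi(g)$ and $W'\circ\pi(g)$ are white noises, independent of each other and of $(g_j)_{j\geq k}$. So $g_k$ and the two right sides have the joint law of $(g_1,Y_s,Z_{n-k+1})$. It follows that
$$I(g_k;Y_s,Z_n\mid g_1,\ldots,g_{k-1})=a_{n-k+1},\qquad I(g_k;Y_s\mid g_1,\ldots,g_{k-1})=h_s.$$
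Write $U=(g_1,\ldots,g_n)$. The chain rule (I2) now gives
\begin{equation}\label{chain}
I(U;Y_s,Z_n)=a_1+\cdots+a_n,\qquad I(U;Y_s)=nh_s.
\end{equation}

Given $U$, the variable $Z_n$ is a function of $W'$ alone. So it is conditionally independent of $Y_s$. Moreover, by (I4), \eqref{CM} and \eqref{energy},
$$I(U;Z_n)\leq\frac\delta2\,\E\Vert b(w_n)\Vert^2=\frac{n\delta\ell}{2}.$$
Combining this with (I3) and \eqref{chain}, we obtain
$$\frac{a_1+\cdots+a_n}{n}\leq h_s+\frac{\delta\ell}{2}\qquad(n\geq1).$$
Hence $\liminf_n a_n\leq h_s+\delta\ell/2$, and \eqref{liminf} completes the proof of \eqref{lipschitz}.

Thus $s\mapsto h_s$ is finite and continuous. By the intermediate value theorem, the ergodic spaces $X_s$ realize every value in $[0,h_\mu(B_b))$. The endpoint is realized by $B_b$.
\end{proof}

To obtain full realization, it remains to show that $B_b$ is the whole Poisson boundary. For countable groups we have the following criterion. Its proof shows that two walks with the same value of $b_\infty$ must pass near each other.

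\begin{theorem}\label{identification}
Let $G$ be countable and nonamenable, and suppose that $H(\mu)<\infty$. Let $b$ be an unbounded cocycle into a strongly $L^p$ representation $\pi$, with $\int\Vert b\Vert^2\dd\mu<\infty$. Then $B_b$ is the Poisson boundary, and $\Ent(G,\mu)=[0,h(\mu)]$.
\end{theorem}

\begin{proof}
By Lemma \ref{gap}(3), $\pi$ is nonamenable. So Theorem \ref{main} applies once $b$ is made harmonic. By \eqref{shannon}, it suffices to show that $\eta=h(\mu)-h_\mu(B_b)$ is zero. For an $\CH$-valued random variable $V$, write $\Vert V\Vert_q=(\E\Vert V\Vert^q)^{1/q}$.

\emph{Step 1. There are $c>0$ and $K\in\N$ such that}
\begin{equation}\label{step1}
\big\Vert\E[b(w_N)\mid b_\infty]\big\Vert_2^2\geq cN\quad\text{for all large }N\in K\N.
\end{equation}

Choose a finite set $S\subset G$ with $\sum_{g\in S}\mu(g)\Vert b(g)\Vert^2\geq\ell/2$. For $n\geq1$, let
$$T_n=\{g\in G\mid\mu^{\ast k}(g)\geq e^{-2nH(\mu)}\text{ for some }0\leq k<n\}.$$
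Then $|T_n|\leq ne^{2nH(\mu)}$. Since $H(\mu^{\ast k})\leq kH(\mu)$, Markov's inequality gives $\PP(w_k\in T_n)\geq1/2$ for $0\leq k<n$.

Let $Q$ be the orthogonal projection onto the span of $\pi(T_n)b(S)$. It has finite rank. So $Qb_\infty=\sum_kQd_k$ is an $\CH$-valued random variable, and it is a function of $b_\infty$. The terms of this series are orthogonal in $L^2$, and $Qd_k=d_k$ whenever $w_{k-1}\in T_n$ and $g_k\in S$. Hence
$$\Vert Qb_\infty\Vert_2^2\geq\sum_{k=1}^n\E\Vert Qd_k\Vert^2\geq\frac{n\ell}{4}.$$
On the other hand, \eqref{dk} gives
$$\Vert Qb_\infty-Qb(w_N)\Vert_2^2=\sum_{k>N}\E\Vert Qd_k\Vert^2\leq|S|\,ne^{2nH(\mu)}\,\frac{C\ell\,\theta^N}{1-\theta}.$$
Fix $K$ with $\theta^Ke^{2H(\mu)}<1$, and take $N=Kn$. For large $n$ the right side is at most $1$. Therefore
$$\big\Vert\E[b(w_N)\mid b_\infty]\big\Vert_2\geq\big\Vert\E[Qb(w_N)\mid b_\infty]\big\Vert_2\geq\tfrac12\sqrt{n\ell}-1.$$
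This proves \eqref{step1} with $c=\ell/(5K)$.

\emph{Step 2. Two walks with the same $b_\infty$ pass near each other.}

Let $\epsilon=c/(4(\ell+1))$, and let $\CH_0$ be a dense subspace on which the coefficients of $\pi$ are in $\ell^p(G)$. Choose $a:G\to\CH_0$ with finite range such that
$$\int a\,\dd\mu=0,\qquad\int\Vert a-b\Vert^2\dd\mu\leq\epsilon.$$
To do so, approximate $b$ by a function with finite range in $\CH_0$ and subtract its mean. Put $R=\max\Vert a\Vert$ and
$$M=\sum_{\epsilon N<k\leq N}\pi(w_{k-1})a(g_k).$$
By orthogonality of martingale differences, $\Vert b(w_N)-M\Vert_2^2\leq\epsilon N(\ell+1)=cN/4$. So \eqref{step1} gives $\Vert\E[M\mid b_\infty]\Vert_2^2\geq cN/4$.

We also need a fourth moment bound. For $m,x\in\CH$ with $\Vert x\Vert\leq R$,
$$\Vert m+x\Vert^4\leq\Vert m\Vert^4+4\Vert m\Vert^2\langle m,x\rangle+10R^2\Vert m\Vert^2+2R^4.$$
Apply this to the successive partial sums of $M$ and take expectations. The second term on the right has mean zero, and we get $\E\Vert M\Vert^4\leq5R^4N^2$.

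Let $(\tilde w_n)$ be a copy of the walk that has the same $b_\infty$ and is conditionally independent of $(w_n)$ given $b_\infty$. Define $\tilde M$ from this copy in the same way as $M$. Then
\begin{equation}\label{overlap}
\E\langle M,\tilde M\rangle=\big\Vert\E[M\mid b_\infty]\big\Vert_2^2\geq cN/4.
\end{equation}
Put
$$F_N=\{g\in G\mid|\langle u,\pi(g)v\rangle|>N^{-2}\text{ for some }u,v\in a(G)\}.$$
The finitely many coefficients involved lie in $\ell^p(G)$, so $|F_N|=O(N^{2p})$. Let $E_N$ be the event that $w_{j-1}^{-1}\tilde w_{k-1}\in F_N$ for some $\epsilon N<j,k\leq N$. Outside $E_N$, expanding the inner product gives $|\langle M,\tilde M\rangle|\leq1$. By \eqref{overlap} and H\"older's inequality,
$$cN/4\leq1+\Vert M\Vert_4\Vert\tilde M\Vert_4\,\PP(E_N)^{1/2}\leq1+\sqrt5R^2N\,\PP(E_N)^{1/2}.$$
So $\PP(E_N)$ is bounded away from $0$ for large $N\in K\N$.

\emph{Step 3. We have $\eta=0$.}

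Suppose that $\eta>0$. Let $p_j$ be the conditional law of $w_j$ given $b_\infty$. Let $A_N$ be the event that $p_j(w_j)\leq e^{-\eta j/2}$ for all $j\geq\epsilon N-1$. By \eqref{shannon}, $\PP(A_N)\to1$.

Condition on $b_\infty$ and on the whole path $(\tilde w_n)$. The law of $w_j$ is still $p_j$. On $E_N$, one of at most $N$ variables $w_{j-1}$ lies in the set $\bigcup_{k\leq N}\tilde w_{k-1}F_N^{-1}$. This set is now fixed and has at most $N|F_N|$ elements. Hence
$$\PP(E_N\cap A_N)\leq N^2|F_N|\,e^{-\eta(\epsilon N-1)/2}\longrightarrow0.$$
Thus $\PP(E_N)\to0$, which contradicts Step 2.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm B}]
(i) Since $\beta_1^{(2)}(G)>0$, the group is nonamenable and has an unbounded cocycle $b$ into the regular representation \cite{BV97}. Taking real or imaginary parts, we may assume that $b$ is real. The regular representation is strongly $L^2$, and $\Vert b(g)\Vert$ is at most a constant times the word length of $g$. The finite second moment therefore gives $\int\Vert b\Vert^2\dd\mu<\infty$. It also gives $H(\mu)<\infty$. So Theorem \ref{identification} applies.

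(ii) Restrict the cocycle of Lemma \ref{rank one} to $G$. It is unbounded because $G$ is infinite and discrete, and it satisfies $\Vert b(g)\Vert^2\leq d(o,go)$. For large $p$,
$$H(\mu)\leq p\int d(o,go)\,\dd\mu(g)+\log\sum_{g\in G}e^{-p\,d(o,go)}<\infty.$$
Again Theorem \ref{identification} applies.

(iii) Give the vertex set of the complex its combinatorial metric, which is hyperbolic and locally finite. Fix a vertex $o$. There are finitely many orbits of half-spaces, so the set $\mathfrak H$ of half-spaces with infinite orbit is cofinite. Let $\pi$ be the permutation representation on $\ell^2(\mathfrak H)$.

The stabilizer of an element of $\mathfrak H$ acts cocompactly on the bounding hyperplane. So it is a quasiconvex subgroup of infinite index. By \cite{Kap02}, the coset space of such a subgroup has no $G$-invariant mean. Hence $\mathfrak H$ has no invariant mean, and $\pi$ is nonamenable.

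For a vertex $x$, let $\chi_x$ be the indicator function of $\{\mathfrak h\in\mathfrak H\mid x\in\mathfrak h\}$. Then $b_0(g)=\chi_{go}-\chi_o$ is a cocycle with $\Vert b_0(g)\Vert^2=2d(o,go)+O(1)$. So Theorem \ref{main} applies to the harmonic cocycle $b(g)=b_0(g)+\pi(g)u-u$, for the appropriate $u$. By \eqref{decay}, $\langle\pi(w_n)u,\delta_{\mathfrak h}\rangle\to0$ almost surely. Therefore
$$\langle b_0(w_n),\delta_{\mathfrak h}\rangle\longrightarrow b_\infty(\delta_{\mathfrak h})+\langle u,\delta_{\mathfrak h}\rangle\qquad(\mathfrak h\in\mathfrak H).$$
Thus each $\mathfrak h\in\mathfrak H$ contains $w_no$ either for all large $n$ or for only finitely many $n$, and $b_\infty$ determines which case occurs. Let $\Sigma$ be the set of those $\mathfrak h\in\mathfrak H$ that contain $w_no$ for all large $n$ and do not contain $o$.

By \cite[Section 7]{Ka00}, the walk converges almost surely to a point of the Gromov boundary, and this limit point realizes the Poisson boundary. In particular $d(o,w_no)\to\infty$. So, along a subsequence, geodesics from $o$ to $w_no$ converge to a ray. Each hyperplane crossed by this ray separates $o$ from infinitely many $w_no$. It follows that $\Sigma$ is infinite.

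The Gromov product of two vertices at $o$ is the number of hyperplanes that separate $o$ from both. So two paths with the same infinite set $\Sigma$ have the same limit point. Hence the limit point is a function of $b_\infty$, that is, $B_b=B$. We conclude by Theorem \ref{main}.
\end{proof}

For Lie groups, $B_b$ is identified by the structure of parabolic subgroups. The argument also covers products.

\begin{theorem}\label{Lie}
Let $G$ be a connected semisimple Lie group with finite center, each of whose simple factors is locally isomorphic to some $\SO(n,1)$ or $\SU(n,1)$. If $\mu$ has finite first moment in the symmetric space, then $\Ent(G,\mu)=[0,h(\mu)]$.
\end{theorem}

\begin{proof}
Apply Lemma \ref{rank one} to each simple factor of the adjoint group of $G$. Let $\pi$ and $b$ be the direct sums of the resulting representations and cocycles. By Lemma \ref{gap}(3), $\pi$ is a finite sum of nonamenable representations, so it is nonamenable. The moment assumption gives $\int\Vert b\Vert^2\dd\mu<\infty$. After making $b$ harmonic, it is still unbounded on every simple factor of $G$. By Theorem \ref{main}, it remains to show that $B_b=B$.

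By Furstenberg's theorem (\cite{Fu63a}, see also \cite{Fur02}), $B=G/P$ for a minimal parabolic subgroup $P$. Hence $B_b=G/P'$ for a parabolic subgroup $P'\supset P$. Suppose that $P'\neq P$. All simple factors have real rank one, so $P'$ contains one of them, say $G_1$. Since $G_1$ is normal, it acts trivially on $B_b$. For $g\in G_1$, formula \eqref{equivariance} then reads
$$b_\infty(v)=b_\infty(\pi(g)^{-1}v)+\langle b(g),v\rangle\qquad(v\in\CH).$$
Integrating against $\nu_B$ and using Lemma \ref{limit}, we get $b(g)=0$. This contradicts the unboundedness of $b$ on $G_1$. So $P'=P$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm A}]
(i) $\Leftrightarrow$ (ii): This is the classical description of the simple Lie groups with property (T), together with the fact that a lattice has property (T) exactly when the ambient group does \cite{BHV08}.

(i) $\Rightarrow$ (iv): Use Theorem \ref{Lie} if $G=L$, and Theorem \ref{thm B}(ii) if $G$ is a lattice.

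(iv) $\Rightarrow$ (iii): The group $G$ is nonamenable, so $h(\mu)>0$.

(iii) $\Rightarrow$ (ii): This is Nevo's theorem \cite{Ne03}, whose short proof we recall. Let $(X_n,\nu_n)$ be ergodic stationary spaces whose entropies are positive and tend to $0$. Let $\kappa_n$ be their Koopman representations. The squared Hellinger distance is at most the relative entropy, so by \eqref{h=I},
$$\int\Vert\kappa_n(g)1-1\Vert^2\dd\mu(g)\leq h_\mu(X_n,\nu_n)\longrightarrow0.$$
By Lemma \ref{gap}(1), $\bigoplus_n\kappa_n$ has almost invariant vectors. If $G$ had property (T), then some $\kappa_n$ would have a nonzero invariant vector. This would give an invariant probability measure that is absolutely continuous with respect to $\nu_n$, hence equal to $\nu_n$. Then $h_\mu(X_n,\nu_n)=0$, a contradiction.
\end{proof}

\begin{thebibliography}{ACHZ08}

\bibitem[AIM21]{AIM21} Y. Arano, Y. Isono and A. Marrakchi, \emph{Ergodic theory of affine isometric actions on Hilbert spaces}, Geom. Funct. Anal. 31 (2021).

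\bibitem[ACHZ08]{ACHZ08} E. Arias-Castro, E. Cand\`es, H. Helgason and O. Zeitouni, \emph{Searching for a trail of evidence in a maze}, Ann. Statist. 36 (2008).

\bibitem[Be90]{Be90} B. Bekka, \emph{Amenable unitary representations of locally compact groups}, Invent. Math. 100 (1990).

\bibitem[BHV08]{BHV08} B. Bekka, P. de la Harpe and A. Valette, \emph{Kazhdan's property (T)}, Cambridge University Press, 2008.

\bibitem[BV97]{BV97} B. Bekka and A. Valette, \emph{Group cohomology, harmonic functions and the first $L^2$-Betti number}, Potential Anal. 6 (1997).

\bibitem[Bo14]{Bo14} L. Bowen, \emph{Random walks on random coset spaces with applications to Furstenberg entropy}, Invent. Math. 196 (2014).

\bibitem[BHT16]{BHT16} L. Bowen, Y. Hartman and O. Tamuz, \emph{Property (T) and the Furstenberg entropy of nonsingular actions}, Proc. Amer. Math. Soc. 144 (2016).

\bibitem[BZ23]{BZ23} J. Brieussel and T. Zheng, \emph{Furstenberg entropy spectra of stationary actions of semisimple Lie groups}, arXiv preprint, 2023.

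\bibitem[CHH88]{CHH88} M. Cowling, U. Haagerup and R. Howe, \emph{Almost $L^2$ matrix coefficients}, J. Reine Angew. Math. 387 (1988).

\bibitem[FH74]{FH74} J. Faraut and K. Harzallah, \emph{Distances hilbertiennes invariantes sur un espace homog\`ene}, Ann. Inst. Fourier 24 (1974).

\bibitem[Fur02]{Fur02} A. Furman, \emph{Random walks on groups and random transformations}, Handbook of dynamical systems, Vol. 1A, North-Holland, 2002.

\bibitem[Fu63a]{Fu63a} H. Furstenberg, \emph{A Poisson formula for semi-simple Lie groups}, Ann. of Math. 77 (1963).

\bibitem[Fu63b]{Fu63b} H. Furstenberg, \emph{Noncommuting random products}, Trans. Amer. Math. Soc. 108 (1963).

\bibitem[GSV05]{GSV05} D. Guo, S. Shamai and S. Verd\'u, \emph{Mutual information and minimum mean-square error in Gaussian channels}, IEEE Trans. Inform. Theory 51 (2005).

\bibitem[HT15]{HT15} Y. Hartman and O. Tamuz, \emph{Furstenberg entropy realization for virtually free groups and lamplighter groups}, J. Anal. Math. 126 (2015).

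\bibitem[HY18]{HY18} Y. Hartman and A. Yadin, \emph{Furstenberg entropy of intersectional invariant random subgroups}, Compos. Math. 154 (2018).

\bibitem[Kah85]{Kah85} J.-P. Kahane, \emph{Sur le chaos multiplicatif}, Ann. Sci. Math. Qu\'ebec 9 (1985).

\bibitem[Ka00]{Ka00} V. Kaimanovich, \emph{The Poisson formula for groups with hyperbolic properties}, Ann. of Math. 152 (2000).

\bibitem[KV83]{KV83} V. Kaimanovich and A. Vershik, \emph{Random walks on discrete groups: boundary and entropy}, Ann. Probab. 11 (1983).

\bibitem[Kap02]{Kap02} I. Kapovich, \emph{The nonamenability of Schreier graphs for infinite index quasiconvex subgroups of hyperbolic groups}, Enseign. Math. 48 (2002).

\bibitem[Ne03]{Ne03} A. Nevo, \emph{The spectral theory of amenable actions and invariants of discrete groups}, Geom. Dedicata 100 (2003).

\bibitem[NZ00]{NZ00} A. Nevo and R. Zimmer, \emph{Rigidity of Furstenberg entropy for semisimple Lie group actions}, Ann. Sci. \'Ec. Norm. Sup\'er. 33 (2000).

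\bibitem[Oz18]{Oz18} N. Ozawa, \emph{A functional analysis proof of Gromov's polynomial growth theorem}, Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018).

\bibitem[PW25]{PW25} Y. Polyanskiy and Y. Wu, \emph{Information theory: from coding to learning}, Cambridge University Press, 2025.

\bibitem[RY]{RY} L. Ron-George and A. Yadin, \emph{Full realization of ergodic IRS entropy in $\mathrm{SL}_2(\mathbb Z)$ and free groups}, arXiv preprint.

\bibitem[Zh23]{Zh23} S. Zhou, \emph{Hypertrace and entropy gap characterizations of property (T) for $\mathrm{II}_1$ factors}, arXiv:2312.15110.

\end{thebibliography}

\end{document}
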